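# Sharp exponents for ordered Ramsey numbers of forests and matchings

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a fixed ordered forest $F$, the Ramsey number $R_<(F,K_n)$ is known to be $n^{1+o(1)}$ in many cases, and a conjecture of Tomon would imply this for every $F$. We show that the exponent is unbounded and determine its order of growth: almost every ordering $F$ of the $k$-vertex path satisfies $R_<(F,K_n)=n^{\Theta(\log k)}$ for large $n$. Polynomially superlinear growth already occurs at interval chromatic number three. We also show that the largest ordered Ramsey number of an $n$-vertex matching is $n^{\Theta(\log n)}$, settling a problem of Conlon, Fox, Lee and Sudakov up to the constant in the exponent.

## 1. Introduction

An *ordered graph* is a graph with a linear order on its vertices. Copies must preserve the order and need not be induced. The ordered Ramsey number $R_<(F,G)$ is the least $N$ such that every red/blue colouring of the ordered complete graph $K_N$ contains a red $F$ or a blue $G$. The *interval chromatic number* $\chi_<(F)$ is the least number of independent intervals partitioning $V(F)$. We write $\log$ for $\log_2$.

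An unordered forest has Ramsey number $O(n)$ against $K_n$, by a theorem of Chvátal [5]. How large can $R_<(F,K_n)$ be for a fixed *ordered* forest $F$? The following was known.

* Gishboliner, Kravtsov and Li [7] characterized the ordered trees with $R_<(F,K_n)=O(n)$. They proved $R_<(F,K_n)=\Theta(n\log n)$ for several ordered paths. We know of no larger lower bound in the literature for any fixed forest.
* Every ordered matching has $R_<(F,K_n)=O(n)$, by a theorem of Bourneuf, Cocquet, Tang and Thomassé [3].
* Every ordered forest with $\chi_<(F)=2$ has $R_<(F,K_n)=n^{1+o(1)}$. This follows from Gishboliner and Li's proof [8] of the weak Pach–Tardos conjecture.
* For an arbitrary $k$-vertex ordered forest, Gishboliner and Li [9] proved
$$R_<(F,G)\le 1+(k-1)^{\lceil\log\chi_<(G)\rceil}(|G|-1).\tag{1}$$
In particular, $R_<(F,K_n)\le k\,n^{1+\log k}$.

Tomon [12, Conjecture 1.9] conjectured that $N$-vertex ordered graphs with bounded clique number and no induced copy of a fixed ordered forest have chromatic number $N^{o(1)}$. He gave examples with chromatic number $N^{\Omega(1/\log\log N)}$. The unordered analogue is a theorem of Nguyen, Scott and Seymour [11]. Since an $F$-free graph has clique number less than $|F|$, the conjecture would imply $R_<(F,K_n)=n^{1+o(1)}$ for every ordered forest.

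We show instead that the exponent given by (1) is correct up to a constant factor.

**Theorem 1.** *As $k\to\infty$, almost every ordering $F$ of the $k$-vertex path satisfies*
$$R_<(F,K_n)\ge n^{(\log k)/5000}\qquad\text{for all } n\ge n_0(k).$$
*For every large $k$, the same holds for some ordered forest on at most $k$ vertices whose components are three-edge paths.*

Thus Tomon's conjecture fails strongly. For every $\varepsilon>0$ there is an ordered path whose exclusion, even as a subgraph, allows chromatic number $N^{1-\varepsilon}$.

The next theorem shows that the near-linear bound for $\chi_<(F)=2$ does not extend to $\chi_<(F)=3$. It also disproves the conjecture for triangle-free graphs.

**Theorem 2.** *There are an ordered tree $T$ with $\chi_<(T)=3$ and an $\varepsilon>0$ such that $R_<(T,K_n)\ge n^{1+\varepsilon}$ for all large $n$. The $T$-free graphs showing this are triangle-free.*

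Our last result concerns diagonal Ramsey numbers. Conlon, Fox, Lee and Sudakov [6] and Balko, Cibulka, Král and Kynčl [2] found $n$-vertex ordered matchings $M$ with $R_<(M,M)\ge n^{\Omega(\log n/\log\log n)}$. Li [10] recently extended this to more colours. The upper bound is $n^{O(\log n)}$ [6], and closing the gap is Problem 6.2 of [6]. One ingredient of Theorem 1 removes the factor $\log\log n$.

**Theorem 3.** *There is an absolute constant $c>0$ such that almost every perfect matching $M$ on $[n]$ satisfies $R_<(M,M)\ge n^{c\log n}$. Moreover, for every even $n$ and $2\le\chi\le n$, some perfect matching $M$ on $[n]$ with $\chi_<(M)\le\chi$ satisfies $R_<(M,M)\ge n^{c\log\chi}$.*

By (1), both bounds are tight up to the value of $c$. The second answers Question 1.2 of [9] up to a constant factor.

Section 3 proves Theorem 2 and shows the basic obstruction in its simplest form. Section 4 proves Theorem 3. Sections 5–7 prove Theorem 1. We do not optimize constants.

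## 2. Conventions

The vertices of our host graphs are words of a fixed length over an ordered alphabet, in lexicographic order. In Section 3 several vertices share a word, and ties are broken arbitrarily. Two vertices *separate at* $\ell$ if $\ell$ is the first position in which their words differ.

A *node of depth $t$* is the set of vertices with a given prefix of length $t$. Nodes are intervals, and they form a rooted tree under inclusion. The *apex* of a nonempty vertex set is the deepest node containing it.

Our forests are divided into consecutive intervals called *blocks*. Given a copy of a forest, we identify each block with its image. A *hook* on an ordered triple $(I,I',I'')$ of distinct blocks is a path with edges $zv,vx,xy$, where
$$v\in I,\qquad x\in I',\qquad y,z\in I''.$$

We use four elementary facts. In the first two, $I_1<I_2<\cdots$ are nonempty vertex sets.

**(A)** A node meets at most two of the sets $I_i$ without containing them.

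**(B)** Suppose the $I_i$ have a common apex of depth $\ell-1$ which is not a leaf. Let $J_i$ be the set of $\ell$-th letters occurring in $I_i$. Then $\min J_i<\max J_i\le\min J_{i+1}$. Hence $J_i<J_{i+2}$, and there are fewer sets $I_i$ than letters.

**(C)** In any orientation of a graph $H$, at most $(2D-1)\alpha(H)$ vertices have out-degree less than $D$. Indeed, these vertices induce a $(2D-2)$-degenerate graph.

**(D)** Let $r$ be a positive integer. A probability distribution whose atoms have mass at most $1/r$ is a mixture of uniform distributions on $r$-sets. Similarly, a real vector $f$ with at least $r$ coordinates, $\|f\|_1\le1$ and $\|f\|_\infty\le1/r$ is a convex combination of vectors with exactly $r$ nonzero entries, each $\pm1/r$.

## 3. Interval chromatic number three

Let $Z$ be the ordered tree with edges $13,23,14,25$. In [7, §3.4] there is a construction of $Z$-free ordered graphs with arbitrarily small independence ratio. These graphs are triangle-free. Indeed, each step of that construction takes mutually nonadjacent copies of the previous graph and adds an independent set whose vertices have at most one neighbour in each copy. Fix such a graph $H_0$ on $[b]$ with $\alpha(H_0)\le b/112$.

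**The graph.** Let $\Lambda$ be the graph on the $b2^{b-1}$ pairs $(u,B)$ with $u\in B\subseteq[b]$, in which $(u,B)$ and $(u',B')$ are adjacent when
$$uu'\in E(H_0),\qquad u'\notin B,\qquad u\notin B'.$$
A vertex $x$ of $G_0$ is a sequence $(x_\ell,B_\ell(x))_{\ell=1}^h$ of vertices of $\Lambda$, and its word is $x_1\cdots x_h$. Vertices $x,y$ are adjacent if they separate at some position $\ell$, their $\ell$-th entries are adjacent in $\Lambda$, and $B_j(x)=B_j(y)$ for all $j>\ell$.

**Independent sets.** First we show that $\alpha(\Lambda)\le|\Lambda|/8$. Given an independent set of $\Lambda$, we can orient every edge of $H_0$ as $u\to u'$ so that all members $(u,B)$ of the set have $u'\in B$. By (C), at most $7b/112=b/16$ letters have out-degree less than four. Every other letter occurs in at most $2^{b-5}$ members. Each of these two kinds of letter therefore contributes at most $|\Lambda|/16$ members.

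Now let $(X_\ell,B_\ell)_{\ell\le h}$ be uniformly distributed on an independent set $S$ of $G_0$. Given $X_{<\ell}$ and $B_{>\ell}$, the pair $(X_\ell,B_\ell)$ is supported on an independent set of $\Lambda$. Writing $\operatorname{Ent}$ for entropy, we obtain
$$\log\frac{|\Lambda|}8\ge\operatorname{Ent}(X_\ell,B_\ell\mid X_{<\ell},B_{>\ell})\ge\operatorname{Ent}(X_\ell\mid X_{<\ell},B)+\operatorname{Ent}(B_\ell\mid B_{>\ell},X).$$
Summing over $\ell$ gives
$$h\log\frac{|\Lambda|}8\ge\operatorname{Ent}(X\mid B)+\operatorname{Ent}(B\mid X)=2\log|S|-\operatorname{Ent}(X)-\operatorname{Ent}(B).$$
Since $\operatorname{Ent}(X)+\operatorname{Ent}(B)\le h\log(2|\Lambda|)$, it follows that
$$\alpha(G_0)\le(|\Lambda|/2)^h,\qquad |G_0|=|\Lambda|^h.\tag{2}$$

**The obstruction.** For nodes $P'\subset P$, we claim:

$(*)$ There are no edges $zv,vx,xy$ with $v\notin P$, $x\in P\setminus P'$ and $y,z\in P'$, even if $y=z$ is allowed.

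Suppose there are, and let $x,y$ separate at $j$. Then $y_j=z_j$. The vertex $v$ separates from $x$ and $z$ before position $j$, so $B_j(x)=B_j(v)=B_j(z)\ni y_j$. This contradicts the edge $xy$.

In particular $G_0$ is triangle-free, since a triangle either projects to a triangle of $H_0$ or violates $(*)$.

**The forest.** Let $F$ have three consecutive *parts*, each consisting of 21 blocks. Its components are vertex-disjoint copies of the following:

* a hook on every ordered triple of blocks from three different parts;
* a copy of $Z$ with vertex $i$ in $I_i$, for all blocks $I_1<\dots<I_5$ of which the first two lie in one part and the last three in another.

The order inside blocks is arbitrary. Suppose that $G_0$ contains $F$.

*Claim. Given two families of seven blocks, taken from two different parts, some node contains a block of one family and is disjoint from a block of the other.*

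Otherwise, let $P$ be deepest among the fourteen apexes. It contains a block of one family, so it meets all blocks of the other and, by (A), contains five of them. For the same reason it contains five blocks of the first family. These ten blocks have apex $P$. The node $P$ is not a leaf, because it contains edges. By (B), the copy of $Z$ on the blocks numbered $1,3,6,8,10$ projects to a copy of $Z$ in $H_0$. This proves the claim.

Let $P$ now be a deepest node containing seven blocks from each of two parts. It meets every block of the third part, since otherwise the claim and a suitable hook contradict $(*)$. By (A), it therefore contains seven blocks of the third part too. Repeating the argument, $P$ meets every block, so it contains the seven middle blocks of each part.

By the choice of $P$, no child of $P$ meets middle blocks of two different parts. By the claim, some middle block lies in a single child of $P$. Take a hook with $y,z$ in this block and $v,x$ in middle blocks of the other two parts. It projects to a triangle of $H_0$, a contradiction.

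So $G_0$ is $F$-free. Adding edges between different parts turns $F$ into a tree $T$ with $\chi_<(T)=3$. Theorem 2 now follows from (2). ∎

## 4. A colouring with no large interval minor

The lower bounds in [2, 6] use lexicographic powers of Ramsey colourings. There the colour of a pair is decided at the position where its words separate. We instead give the colour a small chance of being decided at each position from then on.

Throughout this section $w$ is sufficiently large and $q=2^w$.

**Lemma 4.** *For $1\le d\le w$ there is a red/blue colouring of the pairs of $[q]^d$ with the following property. Let $\mathcal A$ be a family of at least $q^{11}$ nodes of the same depth, partitioned into classes of size at most $16^{-d-1}|\mathcal A|$. Then for each colour there are two nodes in different classes such that all pairs between them have that colour.*

*Proof.* Let $p=q^{-6}$. For every $t\le d$ and every pair $\{u,v\}\subseteq[q]^t$ with $u_1\ne v_1$, independently mark the pair red with probability $p/2$, mark it blue with probability $p/2$, or leave it unmarked.

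If $x,y\in[q]^d$ separate at $i$, give $xy$ the colour of the shortest marked pair among
$$\{x_i\cdots x_j,\ y_i\cdots y_j\},\qquad i\le j\le d.$$
If none is marked, colour $xy$ red.

We show that two properties hold with high probability.

**(i)** For every $t\le d$, every set of $2\cdot16^t$ words of length $t$ contains fewer than $2t16^t$ marked pairs.

Put $r=16^t\le q^4$. The failure probability for this $t$ is at most
$$q^{2tr}\binom{2r^2}{2tr}p^{2tr}\le(eqrp)^{2tr}\le(e/q)^{2tr}.$$
These bounds sum to $o(1)$.

Call a nonempty set $B\subseteq[q]^t$ *balanced* if, for every $j\le t$, each word of length $j$ is a prefix of at most $16^{-j}|B|$ members of $B$.

**(ii)** Let $B\subseteq[q]^t$ be balanced, with $|B|\ge q^7$, and partitioned into classes of size at most $|B|/16$. Call $\{u,v\}\subseteq B$ *live* if $u_1\ne v_1$, the two words lie in different classes, and no pair $\{u_{\le j},v_{\le j}\}$ with $j<t$ is marked. Then some live pair is marked red and some live pair is marked blue.

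Condition on the marks of lengths less than $t$, and assume that they satisfy (i). Choose $u,v\in B$ independently and uniformly. By (D), the law of $u_{\le j}$ is a mixture of uniform laws on sets of size $16^j$. By (i), the product of two such sets contains at most $4j16^j$ marked ordered pairs when $j<t$. So the probability that $\{u,v\}$ is not live is at most
$$\frac1{16}+\frac1{16}+\sum_{j\ge1}\frac{4j}{16^j}<\frac12.$$
Thus there are at least $|B|^2/4$ live pairs. The probability that none receives a given mark is at most $e^{-p|B|^2/8}\le e^{-q|B|/8}$. For each $t$ and each size $n$, there are at most $q^{tn}n^n\le2^{2w^2n}$ choices of $B$ and its partition. A union bound proves (ii).

Fix marks satisfying (ii), and regard $\mathcal A$ as a set of prefixes. For a word $z$, let $\mathcal A_z=\{u:zu\in\mathcal A\}$. Choose $z$ maximizing $16^{|z|}|\mathcal A_z|$. Then $B=\mathcal A_z$ is balanced, and $|B|\ge16^{-d}|\mathcal A|\ge q^7$. Its inherited classes have size at most $|B|/16$.

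By (ii), $B$ contains a live pair $\{u,v\}$ marked with the desired colour. All pairs between the nodes $zu$ and $zv$ have that colour. ∎

**Corollary 5.** *For $d=w$, each colour class $H$ of this colouring satisfies:*

* **(H1)** $\alpha(H)<q^{11}$.
* **(H2)** *There do not exist $q^{13}$ vertex sets $I_1<I_2<\cdots$ with an edge between every two.*

*Proof.* Apply Lemma 4 with singleton classes, which is allowed since $16^{w+1}\le q^{11}$. Nodes of depth $w$ give (H1).

Given sets $I_1<I_2<\cdots$ with an edge between every two, the lemma shows that they have fewer than $q^{11}$ distinct apexes of each depth. By (B), each node is the apex of at most $q$ of the sets. So there are at most $(w+1)q^{12}<q^{13}$ sets. ∎

**Proof of Theorem 3.** Order a matching with $n/2$ edges by assigning independent uniform points of $[0,1]$ to its vertices. Let $q$ be the largest power of two with $q^{39}\le n$, and cut $[0,1]$ into $m=q^{13}$ equal intervals. With probability at least $1-m^2e^{-n/m^2}=1-o(1)$, every two intervals are joined by an edge. In that case (H2) gives $R_<(M,M)>q^w=n^{\Omega(\log n)}$.

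For the second statement, the trivial bound $R_<(M,M)\ge n$ lets us assume that $\chi$, and hence $n$, exceeds any given absolute constant. Let $q=2^w$ be maximal with $q^{37}\le n$, and put
$$d=\min\{w,\lfloor\log_{32}\chi\rfloor-1\}=\Omega(\log\chi).$$
Take $32^{d+1}\le\chi$ consecutive parts, each consisting of $q^{13}$ blocks. Put one matching edge between every two blocks in different parts. This uses at most $(32q^{18})^2\le n$ vertices. Add further edges between the first and last parts to obtain an $n$-vertex matching $M$ with $\chi_<(M)\le\chi$.

Suppose the colouring of $[q]^d$ contains a monochromatic $M$. The blocks of each part have at least $q^{12}$ distinct apexes, so more than $q^{11}$ of these have a common depth. Choose $16^{d+1}$ parts for which this depth is the same. From each, take $q^{11}$ of these apexes, avoiding the last one so that the resulting classes are disjoint.

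Lemma 4 now gives two blocks in different parts with only the other colour between them, a contradiction. Hence $R_<(M,M)>q^d=n^{\Omega(\log\chi)}$. ∎

## 5. The main construction

An *$m$-hook forest* has $m$ blocks and consists of vertex-disjoint hooks, one on each ordered triple of distinct blocks. The order inside blocks is arbitrary.

**Proposition 6.** *Let $w$ be sufficiently large, $q=2^w$ and $s=q^5$. For every $h\ge h_0(w)$ there is an ordered graph $G$ on $N=q^{wsh}$ vertices which contains no $q^{33}$-hook forest and has $\alpha(G)<N^{25/w}$.*

**Proof of Theorem 1 from Proposition 6.** Put $w=\lfloor(\log k)/165\rfloor$ and $m=q^{33}$, so that $k\ge m^5$. An $m$-hook forest has at most $4m^3\le k$ vertices.

Order the $k$-vertex path by independent uniform points of $[0,1]$, and cut $[0,1]$ into $m$ equal intervals. Each of $\lfloor k/4\rfloor$ disjoint three-edge subpaths is a hook on a given triple of intervals with probability $m^{-4}$, independently. So the path contains an $m$-hook forest with probability at least $1-m^3e^{-m/5}=1-o(1)$.

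Let $F$ contain an $m$-hook forest. For large $n$, take $h$ maximal with $q^{25sh}\le n$. Then
$$R_<(F,K_n)>N\ge(n/q^{25s})^{w/25}\ge n^{(\log k)/5000}.\qquad∎$$

We now construct $G$. The alphabet is $\Sigma=[q]^w$, ordered lexicographically and equipped with a graph $H$ satisfying (H1) and (H2). From now on a *letter* is an element of $\Sigma$. Put
$$b=|\Sigma|=q^w,\qquad Q=q^h,\qquad V=\Sigma^{sh},\qquad N=|V|=Q^{ws}.$$
Divide the $sh$ positions into $s$ consecutive *windows* of length $h$. A *$j$-cell* is a node of depth $jh$. We write $[x]_j$ for the $j$-cell containing a vertex, or a deeper cell, $x$.

Edges will be subject to three rules. The graph $H$ limits how many blocks can part ways at a single node. Random tags reproduce the obstruction $(*)$ inside each window. Finally, random equations prevent the blocks from branching in many different windows.

### Equations

Identify $[q]$ with $\mathbb F_q$ and with $\{0,1\}^w$. A letter $u$ is then both a string of $w^2$ bits and a polynomial over $\mathbb F_q$ of degree less than $w$. Fix distinct $\xi_1,\dots,\xi_{w^2}\in\mathbb F_q$. For $\lambda\in[w^2]$, define
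$$\phi_\lambda(u)=(\text{bit }\lambda\text{ of }u,\ u(\xi_\lambda))\in\mathbb F_q^2.$$
As in a Reed–Solomon code,
$$u\ne u'\quad\Longrightarrow\quad\phi_\lambda(u)=\phi_\lambda(u')\text{ for at most }w-1\text{ indices }\lambda.\tag{3}$$

Let $\Gamma$ be the additive group $(\mathbb F_q^2)^h$, of order $Q^2$. Let $\Phi_{\lambda,j}(x)\in\Gamma$ be obtained by applying $\phi_\lambda$ to each letter of $x$ in window $j$.

We will choose an element $\sigma(C,C')\in\Gamma$ for every unordered pair of distinct $j$-cells, $1\le j<s$. Vertices $x,y$ in different $i$-cells are *$(i,\lambda)$-compatible* if
$$\Phi_{\lambda,j+1}(x)+\Phi_{\lambda,j+1}(y)=\sigma([x]_j,[y]_j)\qquad\text{for all }i\le j<s.\tag{4}$$
Call a nonempty set $Y\subseteq V$ *$i$-spread* if, for all $i\le j<s$, each $j$-cell contains at most $Q^{-5(j-i+1)}|Y|$ of its elements.

**Lemma 7.** *One can choose $\sigma$ so that, for all $i$ and $\lambda$, the following holds. If $Y,Y'$ are $i$-spread and no $i$-cell meets both, then some pair in $Y\times Y'$ is $(i,\lambda)$-compatible.*

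*Proof.* We use the flat-source argument of Chor and Goldreich [4]. Choose all values of $\sigma$ independently and uniformly. The characters of $\Gamma$ take values $\pm1$.

Let $i\le j<s$, and let $\psi_i,\dots,\psi_j$ be characters with $\psi_j$ nontrivial. For $j$-cells $C,C'$ in different $i$-cells, put
$$\Psi(C,C')=\prod_{e=i}^j\psi_e\big(\sigma([C]_e,[C']_e)\big).$$
Let $f,f'$ be functions on $j$-cells, each with exactly $r$ nonzero values, all equal to $\pm1/r$. Suppose no $i$-cell contains members of both supports. Condition on the values of $\sigma$ on pairs of $e$-cells with $e<j$. The $r^2$ relevant signs $\Psi(C,C')$ are then independent and uniform. By Hoeffding's inequality, the bound
$$\Big|\sum_{C,C'}f(C)f'(C')\Psi(C,C')\Big|\le\frac{\log N}{\sqrt r}\tag{5}$$
fails with probability at most $2\exp(-r(\log N)^2/2)$. For each $r$ there are at most $s^2N(2N)^{2r}$ choices of the indices, characters and functions. So we can fix $\sigma$ for which (5) always holds.

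Now choose $y\in Y$ and $y'\in Y'$ independently and uniformly. By Fourier inversion, $|\Gamma|^{s-i}$ times the probability that they are compatible equals
$$\sum_{\psi_i,\dots,\psi_{s-1}}\mathbb E\prod_{e=i}^{s-1}\psi_e\big(\Phi_{\lambda,e+1}(y)+\Phi_{\lambda,e+1}(y')+\sigma([y]_e,[y']_e)\big).$$
The term with all characters trivial is $1$. A term whose last nontrivial character is $\psi_j$ has the form of the sum in (5), with
$$f(C)=\frac1{|Y|}\sum_{y\in Y\cap C}\ \prod_{e=i}^j\psi_e(\Phi_{\lambda,e+1}(y))$$
and the analogous function $f'$ for $Y'$.

Put $r=Q^{5(j-i+1)}$. Then $\|f\|_1\le1$ and $\|f\|_\infty\le1/r$, and at least $r$ of the $j$-cells meet $Y$. The same holds for $f'$ and $Y'$. Apply (D) on the cells meeting $Y$ and on those meeting $Y'$. By bilinearity, (5) holds for $f,f'$.

There are at most $Q^{2(j-i+1)}$ terms with this value of $j$. Hence the nontrivial terms have total absolute value at most $sQ^{-1/2}\log N<1$, and the probability is positive. ∎

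### Tags

Let $\mathcal G$ be a family of at most $b^{q^2+1}$ functions $\Sigma\to\mathbb F_q$ such that a uniformly random member takes independent uniform values at any $q^2+1$ distinct letters. For example, identify $\Sigma$ with $\mathbb F_b$, and compose the polynomials of degree at most $q^2$ with a fixed linear surjection $\mathbb F_b\to\mathbb F_q$.

A *tag* is a tuple $\tau=(g^*,(g^a)_{a\in\mathbb F_q})\in\mathcal T:=\mathcal G^{q+1}$. For $a\in\mathbb F_q$, we say that $\tau$ *$a$-permits* an ordered pair of letters $(u,u')$ if
$$g^*(u')=a\qquad\text{and}\qquad g^c(u')\ne g^c(u)\text{ for every }c\in\mathbb F_q.$$
Fix $a$, $u$, and $q^2$ distinct letters $u'\ne u$. A random tag $a$-permits each of the pairs $(u,u')$ independently, with probability $q^{-1}(1-1/q)^q\ge1/(4q)$. Therefore
$$\Pr(\tau\text{ $a$-permits none of these pairs})\le e^{-q/4}.\tag{6}$$

We will give each vertex $x$ a tag $\tau_\ell(x)$ at every position $\ell$. If this tag is $(g^*,(g^c)_c)$, then the *$a$-signature* of $x$ at $\ell$ is the pair $(g^a,g^a(x_\ell))$, consisting of a function and one of its values.

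The *label* $L_i(x)\in\Omega:=\mathcal T^h$ is the sequence of tags of $x$ in window $i$. Note that
$$s|\Omega|\le sQ^{w(q^2+1)(q+1)}\le Q^{q^4}.$$
The next lemma is a counting step in the spirit of Alon and Rödl [1].

**Lemma 8.** *The tags can be chosen so that every $Y\subseteq V$ with $|Y|\ge Q^{q^4}$ satisfies*
$$\prod_{i=1}^s\frac{|L_i(Y)|}{|\Omega|}\ge N^{-2}.$$

*Proof.* Choose the tags independently and uniformly, and put $r=Q^{q^4}$. There are at most $2^{s|\Omega|}\le2^r$ product sets $\Omega_1\times\dots\times\Omega_s\subseteq\Omega^s$. A product set of density less than $N^{-2}$ contains the label sequences of $r$ vertices with probability at most $N^rN^{-2r}$. Since $(2/N)^r<1$, the lemma follows. ∎

### The graph

Fix $\sigma$ and tags as in Lemmas 7 and 8. Suppose $x,y\in V$ separate at position $\ell$, in window $i$. Let $\lambda$ be the first bit in which $x_\ell$ and $y_\ell$ differ. Then $xy$ is an edge of $G$ if all three of the following hold.

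* **(E1)** $x_\ell y_\ell\in E(H)$.
* **(E2)** For some $a\in\mathbb F_q$, called the *type* of the edge, $\tau_\ell(x)$ $a$-permits $(x_\ell,y_\ell)$, $\tau_\ell(y)$ $a$-permits $(y_\ell,x_\ell)$, and $x,y$ have the same $a$-signature at every later position of window $i$.
* **(E3)** $x$ and $y$ are $(i,\lambda)$-compatible.

## 6. The graph contains no large hook forest

Suppose $G$ contains an $m$-hook forest with $m\ge3$. We show that $m<q^{33}$.

Call a node *heavy* if it contains a block, and a *fork* if it has at least two heavy children. A node of depth $\ell-1$ *belongs to* the window containing position $\ell$. Every block has at least two vertices, so its apex is not a leaf and belongs to some window.

**Step 1. Every node has fewer than $q^{13}$ heavy children and is the apex of fewer than $2q^{13}$ blocks.**

Every two blocks are joined by an edge. By (E1), the letters of the heavy children form a clique in $H$, so (H2) gives the first statement. For the blocks with a given apex, the sets $J_1<J_3<J_5<\cdots$ from (B) are pairwise joined by edges of $H$. So (H2) also gives the second statement.

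**Step 2. A chain of nodes belonging to one window contains at most one fork and at most six apexes of blocks.**

We first rule out nodes $P\supset P'\supset P''$, with depths in $[(i-1)h,ih]$, and blocks
$$I\subseteq P\setminus P',\qquad I'\subseteq P'\setminus P'',\qquad I''\subseteq P''.\tag{7}$$
Take the hook $zvxy$ on $(I,I',I'')$. The vertex $v$ separates from $x$ and $z$ at the same position $\ell$, and $x_\ell=z_\ell$. The vertices $x,y$ separate at a position $\ell'>\ell$, and $y_{\ell'}=z_{\ell'}$. Both positions lie in window $i$.

The edges $vx$ and $vz$ have the same type $a=g^*(x_\ell)$, where $g^*$ comes from $\tau_\ell(v)$. Hence $x,v,z$ have the same $a$-signature at $\ell'$. The function $g^a$ in $\tau_{\ell'}(x)$ therefore satisfies
$$g^a(x_{\ell'})=g^a(z_{\ell'})=g^a(y_{\ell'}).$$
So $\tau_{\ell'}(x)$ does not permit $(x_{\ell'},y_{\ell'})$ with any type. This contradicts the edge $xy$, and (7) is impossible.

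Two distinct nested forks $P\supset P'$ in one window would give (7), with $P''$ a heavy child of $P'$.

Suppose that $P_1\supset\dots\supset P_7$ are distinct apexes in one window, of blocks $I_1,\dots,I_7$ respectively. By (A), one of $I_1,I_2,I_3$ is disjoint from $P_4$, and one of $I_4,I_5,I_6$ is disjoint from $P_7$. This gives (7) for $P_1,P_4,P_7$, completing Step 2.

**Step 3. There are at most $q^{14}$ minimal heavy nodes.**

Write the prefixes of the minimal heavy nodes as binary strings. They form a prefix-free set $\mathcal L$. A *branch point* is a binary string $\beta$ such that both $\beta0$ and $\beta1$ are prefixes of members of $\mathcal L$. The bit following $\beta$ is bit number $\lambda(\beta)$ of the letter at some position $\ell(\beta)$. We call $\lambda(\beta)$ the *index* of $\beta$, and say that $\beta$ lies in the window containing $\ell(\beta)$.

Let $\beta$ be a proper prefix of another branch point $\beta'$. There are two cases.

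*They lie in the same window.* The nodes of depths $\ell(\beta)-1$ and $\ell(\beta')-1$ that they determine are nested forks. By Step 2, $\ell(\beta)=\ell(\beta')$. In particular, $\lambda(\beta)\ne\lambda(\beta')$.

*The point $\beta'$ lies in a later window, say $j+1$.* Fix members of $\mathcal L$ extending $\beta'0$ and $\beta'1$, and let $u,u'$ be their letters at position $\ell(\beta')$. Take a third member which leaves $\beta$ in the direction opposite to $\beta'$. A hook gives a vertex $v$ in the third node with neighbours $x,z$ in the first two. Both edges satisfy (4) with $\lambda=\lambda(\beta)$, and $[x]_j=[z]_j$. Therefore $\Phi_{\lambda,j+1}(x)=\Phi_{\lambda,j+1}(z)$, and so
$$\phi_{\lambda(\beta)}(u)=\phi_{\lambda(\beta)}(u').\tag{8}$$
Since $u,u'$ differ in bit $\lambda(\beta')$, we again have $\lambda(\beta)\ne\lambda(\beta')$.

Thus the branch points along any path have distinct indices. For a fixed $\beta'$, we may use the same $u,u'$ in (8) for every $\beta$. By (3), a branch point has at most $w-1$ ancestors that are branch points in earlier windows.

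Suppose $\beta$ is the $w$-th branch point on a path from the root. Then every branch point below $\beta$ lies in the same window as $\beta$, and hence at the same position. So the members of $\mathcal L$ below $\beta$ lie in distinct heavy children of one node. By Step 1, there are fewer than $q^{13}$ of them.

Group the members of $\mathcal L$ by their choices at their first $w-1$ branch points. A member that passes fewer branch points forms its own group. There are at most $2^{w-1}$ groups, and each is either a single member or the set of members below a $w$-th branch point. Hence $|\mathcal L|\le q^{14}$.

**Conclusion.** The apex of every block contains a minimal heavy node. By Step 2, each minimal heavy node lies in at most $6s$ apexes. Steps 1 and 3 now give
$$m\le q^{14}\cdot6s\cdot2q^{13}=12q^{32}<q^{33}.$$

## 7. The independence number

Suppose that $S$ is independent in $G$ and $|S|\ge N^{25/w}=Q^{25s}$. We will find a large subset of $S$ with too few labels, contradicting Lemma 8.

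### Regularization

We first pass to a subset in which, for each $j$, every $(j-1)$-cell meeting $S$ contains the same number of $j$-cells meeting $S$.

Process $j=s,s-1,\dots,1$. At stage $j$, all $j$-cells meeting $S$ contain equally many elements of $S$. Let $n_r$ be the number of $(j-1)$-cells containing at least $r$ of these $j$-cells. The total number of these $j$-cells is $\sum_{r\le Q^w}n_r$. So for some $r$, the number $rn_r$ is at least this total divided by $1+\ln Q^w\le Q$. Keep $r$ of the $j$-cells in each of those $n_r$ cells, and discard the rest of $S$.

Write the resulting branching numbers as $Q^{\mu_1},\dots,Q^{\mu_s}$. Then
$$0\le\mu_j\le w,\qquad \sum_j\mu_j\ge24s.$$
Let $t$ be maximal with $\sum_{j>t}\mu_j\ge q^4$. Every $t$-cell meeting $S$ contains at least $Q^{q^4}$ elements of $S$.

Put $\nu_j=\mu_j$ for $j\le t$ and $\nu_j=0$ for $j>t$. Since $\sum_{j>t}\mu_j<q^4+w\le s$, we have $\sum_j\nu_j\ge23s$. Call window $i$ *good* if
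$$\nu_i+\dots+\nu_j\ge22(j-i+1)\qquad\text{for all }i\le j\le s.$$
Every good window satisfies $i\le t$.

There are at least $s/w$ good windows. This is a form of Pliss's lemma. Scanning from left to right, we can partition $[s]$ into good singletons and intervals on which $\nu$ has average less than $22$. Hence $23s\le22s+w\cdot\#\{\text{good windows}\}$.

**Lemma 9.** *If window $i$ is good, then at least half of the $t$-cells $U$ meeting $S$ satisfy*
$$|L_i(S\cap U)|\le Q^{-5w^2}|\Omega|.$$

Granting the lemma, some $U$ satisfies this inequality for at least $s/(2w)$ windows. Then
$$\prod_{i=1}^s\frac{|L_i(S\cap U)|}{|\Omega|}\le Q^{-5ws/2}<N^{-2}.$$
This contradicts Lemma 8. So it remains only to prove Lemma 9.

### Proof of Lemma 9

It suffices to work inside each $(i-1)$-cell separately. Restrict $S$ to one such cell, and let $\mathcal U$ be the family of $t$-cells meeting $S$ there. Renumber the positions of window $i$ as $1,\dots,h$. All vertices of a given $U\in\mathcal U$ have the same letters at these positions.

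**Rich sets.** Call $Y\subseteq S$ *rich* if it meets at least $Q^{-17}|\mathcal U|$ members of $\mathcal U$. For $j\ge i$, a $j$-cell meets at most
$$Q^{-(\nu_i+\dots+\nu_j)}|\mathcal U|\le Q^{-22(j-i+1)}|\mathcal U|$$
members of $\mathcal U$. This has two consequences.

* A subset of a single $i$-cell is not rich.
* Every rich set has an $i$-spread subset, obtained by choosing one of its vertices in each member of $\mathcal U$ that it meets.

**Contexts and cheap letters.** Fix $a\in\mathbb F_q$. The *context* $\kappa_\ell(x)$ of $x$ at $\ell$ consists of the position $\ell$, the letters $x_1,\dots,x_{\ell-1}$, and the $a$-signatures of $x$ at $\ell+1,\dots,h$. The same definition applies to any sequence of $h$ letters and $h$ tags.

For a context $\kappa$ at $\ell$, a letter $u$ and a tag $\tau$, define the *class*
$$S(\kappa,u,\tau)=\{x\in S:\kappa_\ell(x)=\kappa,\ x_\ell=u,\ \tau_\ell(x)=\tau\}.$$
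Let $\mathcal R(\kappa,u)$ be the set of tags $\tau$ for which this class is rich. Call $u$ *cheap for $\kappa$* if $|\mathcal R(\kappa,u)|>e^{-q/4}|\mathcal T|$.

*Claim 1. Every context has at most $2q^{13}$ cheap letters.*

Let $uu'\in E(H)$. Suppose that some $\tau\in\mathcal R(\kappa,u)$ $a$-permits $(u,u')$ and some $\tau'\in\mathcal R(\kappa,u')$ $a$-permits $(u',u)$. Every pair between the two corresponding rich classes then satisfies (E1) and (E2). All these pairs have the same first differing bit, and no $i$-cell meets both classes. By Lemma 7, one of the pairs also satisfies (E3). This contradicts the independence of $S$.

We can therefore orient each edge of $H$ as $u\to u'$ so that no tag in $\mathcal R(\kappa,u)$ $a$-permits $(u,u')$. By (6), a cheap letter has out-degree less than $q^2$. The claim follows from (C) and (H1).

For $x\in S$, let $\ell(x)$ be the first position at which the class of $x$ is not rich. It exists, since a class at position $h$ lies in one $i$-cell. A position $\ell<\ell(x)$ is *costly for $x$* if $x_\ell$ is not cheap for $\kappa_\ell(x)$. Call $x$ *$a$-costly* if it has more than $h/w$ costly positions, and *$a$-cheap* otherwise.

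*Claim 2. For each $U\in\mathcal U$, the labels $L_i(x)$ of the $a$-costly vertices $x\in S\cap U$ have density at most $Q^{-6w^2}$ in $\Omega$.*

Let $u_1,\dots,u_h$ be the letters of $U$ in window $i$. Expose a uniformly random label in the order $\tau_h,\tau_{h-1},\dots,\tau_1$. The context $\kappa_\ell$ formed by these letters and tags is known before $\tau_\ell$ is exposed.

Fix $J\subseteq[h]$, and consider the event that, for all $\ell\in J$, the letter $u_\ell$ is not cheap for $\kappa_\ell$ and $\tau_\ell\in\mathcal R(\kappa_\ell,u_\ell)$. It has probability at most $e^{-q|J|/4}$. The label of every $a$-costly vertex of $S\cap U$ lies in such an event with $|J|>h/w$. The required density is therefore at most
$$2^he^{-qh/(4w)}\le Q^{-6w^2},$$
since $q=2^w$ and $w$ is large.

Let $\mathbf g^a(x)\in\mathcal G^h$ be the sequence of the functions $g^a$ in the tags of $x$ in window $i$.

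*Claim 3. For each $\mathbf g\in\mathcal G^h$, the set of $a$-cheap vertices $x$ with $\mathbf g^a(x)=\mathbf g$ meets at most $Q^{-1}|\mathcal U|$ members of $\mathcal U$.*

We count the possible classes of such a vertex $x$ at position $\ell(x)$.

First specify $\ell(x)$, the set of costly positions, and the values $\mathbf g_j(x_j)$ for $j\in[h]$. There are at most $h2^hQ$ choices, and they determine all the $a$-signatures of $x$ in the window.

Next specify $x_1,\dots,x_{\ell(x)-1}$ from left to right. At each step the context is known. By Claim 1, there are at most $2q^{13}$ choices at a position that is not costly, and there are at most $b$ at a costly position. This gives at most $(2q^{13})^hb^{h/w}=2^hQ^{14}$ choices.

Finally specify the letter and the tag at $\ell(x)$. The number of classes is thus at most
$$hb|\mathcal T|\,4^hQ^{15}\le Q^{16},$$
as $h$ is large in terms of $w$. None of these classes is rich, so each meets fewer than $Q^{-17}|\mathcal U|$ members of $\mathcal U$. This proves Claim 3.

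**Combining the types.** We now let $a$ vary. Let $\rho_a(U)$ be the density in $\mathcal G^h$ of the set
$$\{\mathbf g^a(x):x\in S\cap U\text{ is $a$-cheap}\}.$$
By Claim 3 and double counting, the average of $\rho_a(U)$ over $U\in\mathcal U$ is at most $1/Q$. So at least half of the cells $U\in\mathcal U$ satisfy $\sum_a\rho_a(U)\le2q/Q$. For these cells, the AM–GM inequality gives $\prod_a\rho_a(U)\le(2/Q)^q$.

The sequences $\mathbf g^a$, for $a\in\mathbb F_q$, are distinct coordinates of a label in $\Omega\cong(\mathcal G^h)^{q+1}$. Hence the labels of the vertices of $S\cap U$ that are $a$-cheap for every $a$ have density at most $\prod_a\rho_a(U)$. Every other vertex of $S\cap U$ is $a$-costly for some $a$. By Claim 2, at least half of the cells $U\in\mathcal U$ satisfy
$$\frac{|L_i(S\cap U)|}{|\Omega|}\le(2/Q)^q+qQ^{-6w^2}\le Q^{-5w^2}.$$
This proves Lemma 9. Together with Section 6, it completes the proof of Proposition 6 and of Theorem 1. ∎
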